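# Strict density bounds for polynomial interpolation and sampling on convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Antezana, Marzo and Ortega-Cerdà proved that the density of an interpolating family for polynomials on a smooth convex domain is at most the equilibrium density. We prove that on every convex body of dimension at least three the inequality is strict almost everywhere, and so is the opposite inequality for sampling. The total gap depends only on the dimension and the stability constant. In the plane there is a gap for every convex body other than a centrally symmetric polygon. The main step shows that a convex body with a Riesz basis of exponentials is a centrally symmetric polytope with centrally symmetric facets.

## 1. Introduction

Let $K\subset\mathbb R^n$, $n\ge2$, be a convex body with interior $\Omega$ and pluripotential equilibrium measure $\mu_K$ of mass one. Let $\mathcal P_k$ be the space of polynomials of total degree at most $k$, and $N_k=\dim\mathcal P_k$.

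Throughout, $\mu$ is a finite positive measure on $K$, and $\|p\|$ is the $L^2(\mu)$ norm. We assume:

- the Bernstein–Markov property, $\sup_K|p|\le e^{o(k)}\|p\|$ for $p\in\mathcal P_k$;
- that $\mu$ has a positive continuous density $w$ on a nonempty open set $\Omega_0\subset\Omega$.

Every integrable weight that is positive and continuous on $\Omega$ qualifies, with $\Omega_0=\Omega$ (see §5). This includes all the measures in [AMO].

Let $\mathcal K_k$ be the reproducing kernel of $\mathcal P_k$. Put $\beta_k(x)=\mathcal K_k(x,x)$ and $\kappa_{k,x}=\mathcal K_k(\cdot,x)/\sqrt{\beta_k(x)}$. Consider finite sets $\Lambda_k\subset K$, where $k$ runs through any infinite set of integers. The family is **$C$-interpolating** if, for all coefficients,
$$C^{-1}\sum|c_\lambda|^2\le\Big\|\sum_{\lambda\in\Lambda_k}c_\lambda\kappa_{k,\lambda}\Big\|^2\le C\sum|c_\lambda|^2 .$$
It is **$C$-sampling** if there are weights $a_{k,\lambda}>0$ with
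$$C^{-1}\|p\|^2\le\sum_{\lambda\in\Lambda_k}a_{k,\lambda}|p(\lambda)|^2\le C\|p\|^2\qquad(p\in\mathcal P_k).\tag{1}$$
The definition in [AMO] is the case $a_{k,\lambda}=1/\beta_k(\lambda)$. For interpolating families we always use these weights, and the upper bound in (1) then holds.

### Previous results

For smooth convex domains with Lebesgue measure, and for the classical weights on the ball, Antezana, Marzo and Ortega-Cerdà [AMO] proved that interpolating families satisfy
$$\limsup_k\#(\Lambda_k\cap A)/N_k\le\mu_K(A)$$
for every ball $A\subset\Omega$. The opposite bound for sampling is due to Berman and Ortega-Cerdà [BO]. The paper [AMO] also excludes orthogonal bases of kernels of large degree on the ball, and asks whether a family there can be both sampling and interpolating.

Ortega-Cerdà [OC] and Wan [W] proved that balls and triangles have no Riesz basis of exponentials. Their results also cover convex bodies with $C^2$ boundary [OC] and polytopes with a facet parallel to no other [W].

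Huang [H] identified the local limit of $\mathcal K_k$ on *centrally symmetric* convex bodies. For these bodies he reduced sampling with $N_k+o(N_k)$ nodes to the existence of exponential Riesz bases on local spectral bodies. Using [OC, W], he deduced that sampling needs $(1+c)N_k$ nodes on balls, which answers the question in [AMO], and on smooth, positively curved, symmetric bodies. For general symmetric bodies with $n\ge3$ he obtained a gap when the sampling bounds tend to $1$.

### New results

For $x\in\Omega$, let $B_x$ be the set of $y\in\mathbb R^n$ for which some ellipse
$$x+y\sin s+a(\cos s-1),\qquad s\in\mathbb R,\tag{2}$$
lies in $K$. Here $a\in\mathbb R^n$, and degenerate ellipses are allowed. The set $B_x$ is a convex body symmetric about $0$. Its polar $S_x=B_x^\circ$ is the **local spectrum**. Since $B_x$ is a monotone, homogeneous function of $K-x$, the body $S_x$ depends continuously on $(K,x)$.

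**Theorem A.** *For each $C\ge1$ there is a lower semicontinuous function $\delta_C$, from convex bodies in $\mathbb R^n$ to $[0,1]$, with the following properties. Let $K,\mu$ be as above. Put $\delta(x)=\delta_C(S_x)$ on $\Omega_0$ and $\delta=0$ elsewhere.*

1. *If $(\Lambda_k)$ is $C$-interpolating and $A\subset K$ is closed, then*
$$\limsup_k\frac{\#(\Lambda_k\cap A)}{N_k}\le\int_A(1-\delta)\,d\mu_K .$$
2. *If $(\Lambda_k)$ is $C$-sampling and $A\subset K$ is relatively open, then*
$$\liminf_k\frac{\#(\Lambda_k\cap A)}{N_k}\ge\int_A(1+\delta)\,d\mu_K .$$
3. *The open set $\{x\in\Omega:\delta_C(S_x)>0\}$ has full Lebesgue measure in $\Omega$ if $n\ge3$. It equals $\Omega$ if $K$ is strictly convex. It is nonempty if $n=2$ and $K$ is not a centrally symmetric polygon.*

The bounds also hold at every scale much larger than $1/k$ (Proposition 9).

**Corollary.** *Let $\Omega_0=\Omega$, and suppose that $K$ is not a centrally symmetric planar polygon. There is $c=c(K,C)>0$ such that*
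$$\limsup_k\frac{\#\Lambda_k}{N_k}\le1-c\quad(C\text{-interpolating}),\qquad \liminf_k\frac{\#\Lambda_k}{N_k}\ge1+c\quad(C\text{-sampling}).$$
*For $n\ge3$ one can take $c=c(n,C)$. In particular, no family is both sampling and interpolating.*

No symmetry, smoothness or curvature is assumed, and $C$ is arbitrary. A basic new case is the cube $[-1,1]^3$. Its local spectra are octahedra, to which the nonexistence results quoted above do not apply. The following theorem covers them.

**Theorem B.** *If $S\subset\mathbb R^n$ is a convex body and $L^2(S)$ has a Riesz basis of exponentials $e^{i\gamma\cdot\theta}$ with real frequencies, then $S$ is a centrally symmetric polytope with centrally symmetric facets.*

Debernardi and Lev [DL] constructed exponential Riesz bases on all zonotopes, that is, centrally symmetric polytopes all of whose faces are centrally symmetric. Hence **a convex body in $\mathbb R^2$ or $\mathbb R^3$ has a Riesz basis of exponentials if and only if it is a zonotope.**

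Some planar exception in the Corollary is necessary, since parallelograms and centrally symmetric hexagons admit sampling with $N_k+o(N_k)$ nodes [H]. We do not decide the case of symmetric polygons with eight or more sides. Our constants come from compactness and are not explicit.

## 2. Proof of Theorem B

The use of a distance between projections on a stationary system, and the obstruction by nested projections, come from [OC]. We add iterated boundary limits, a trace, and an index argument at faces of codimension two.

### 2.1. A stationary model

Let $\{e^{i\gamma\cdot\theta}\}_{\gamma\in\Gamma}$ be a Riesz basis of $L^2(S)$. Having such a basis is an affine invariant of $S$. In each of §§2.2, 2.3 and 2.5 we first choose coordinates with $0\in S$ and then make the following construction.

Small uniform perturbations $\gamma+\epsilon_\gamma$ preserve the Riesz basis property. This is Paley–Wiener stability, proved by expanding $e^{i\epsilon_\gamma\cdot\theta}-1$ in its Taylor series. So we can move $\Gamma$ into a fine lattice and dilate, to obtain
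$$\Gamma\subset\mathbb Z^n,\qquad \operatorname{diam}S<1.$$
We identify the dual group of $\mathbb Z^n$ with $[-\pi,\pi)^n$.

On $\ell^2(\mathbb Z^n)$, let $P$ be the Fourier multiplier $1_S$. For $\omega\in\{0,1\}^{\mathbb Z^n}$, let $M_\omega$ be multiplication by $\omega$. The basis property says that $P$ maps the range of $M_{1_\Gamma}$ isomorphically onto the range of $P$. Equivalently [OC, §2],
$$c_0:=\|P-M_{1_\Gamma}\|<1 .$$

Let $X$ be the orbit closure of $1_\Gamma$ under the shifts $(\sigma_x\omega)(y)=\omega(x+y)$. Fix an invariant probability $\mathbb P$ on $X$, and put $V_xf=f\circ\sigma_x$. Translations and strong limits give $\|P-M_\omega\|\le c_0$ for all $\omega\in X$. By modulation and averaging, the same bound holds with $1_S$ replaced by any Fejér mean $b(\theta)=\sum b_xe^{ix\cdot\theta}$ of a translate of $1_S$.

Choose a splitting $n=m+d$. Let $\mathbb Z^n$ act on $X\times\mathbb Z^d$ by
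$$T_{(x',x'')}(\omega,v)=(\sigma_{(x',0)}\omega,\ v+x'').$$
On $\mathcal H=L^2(X\times\mathbb Z^d)$, put $U_xf=f\circ T_x$ and write $U_x=\int e^{ix\cdot\theta}\,dE(\theta)$. Let $Q$ be multiplication by $q(\omega,v)=\omega(0,v)$. For each $y\in X\times\mathbb Z^d$, the sequence $x\mapsto q(T_xy)$ belongs to $X$. Therefore
$$\Big\|\sum b_xU_x-Q\Big\|\le c_0.\tag{3}$$
This is the usual transference argument [CW]. Apply the bound on $\ell^2(\mathbb Z^n)$ to $x\mapsto1_\Delta(x)f(T_xy)$, integrate in $y$, divide by $|\Delta|$, and let the cube $\Delta$ grow.

Call $t$ **regular** if $E(\partial S-t)=0$. Since $\mathcal H$ is separable, $E$ has the same null sets as a finite scalar measure. By Fubini's theorem, almost every $t$ is regular.

Call a Borel set $A$ **good** if $\|E(A)-Q\|\le c_0$. Taking strong limits in (3) shows that $S-t$ is good for regular $t$. Pointwise limits of sequences of good sets are good.

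If $A$ is good, then $E(A)+1-Q$ is invertible and $\mathcal H=E(A)\mathcal H\dotplus\ker Q$. The idempotent onto $E(A)\mathcal H$ along $\ker Q$ is
$$R_A=E(A)\,(E(A)+1-Q)^{-1}.$$
If $A$ and $B$ are good, then $E(A\setminus B)\mathcal H$ and $E(B\setminus A)\mathcal H$ are both complements of $\ker Q+E(A\cap B)\mathcal H$. Hence
$$E(B\setminus A)\,R_B\,E(A\setminus B):\ E(A\setminus B)\mathcal H\to E(B\setminus A)\mathcal H\quad\text{is invertible.}\tag{4}$$

### 2.2. The body is a polytope

The following fact goes back to Klee [Kl].

**Lemma 1.** *If the cone $\mathbb R_{\ge0}(S-p)$ is closed for every $p\in S$, then $S$ is a polytope.*

*Proof.* Otherwise there are distinct extreme points $p_j$ converging to a point, which we take to be $0$. After passing to a subsequence,
$$p_j=\sum_{i=1}^lr_{j,i}u_i,$$
where the $u_i$ are fixed and orthonormal, $r_{j,i}>0$, and $r_{j,i+1}/r_{j,i}\to0$.

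We construct points $q_i\in S\cap(\epsilon_iu_i+\operatorname{span}(u_1,\dots,u_{i-1}))$ with $\epsilon_i>0$. Let $c$ be the barycentre of $0,q_1,\dots,q_{i-1}$. The cone at $c$ contains $\operatorname{span}(u_1,\dots,u_{i-1})$ and $p_j-c$, so it contains $\sum_{i'\ge i}r_{j,i'}u_{i'}$. Being closed, it contains $u_i$. Take $q_i=c+\epsilon_iu_i$ with $\epsilon_i$ small.

The coordinates of $p_j$ in the basis $(q_i)$ are $(1+o(1))r_{j,i}/\epsilon_i$. For large $j$, the point $p_j$ thus lies in the relative interior of $\operatorname{conv}(0,q_1,\dots,q_l)\subset S$. So it is not extreme, a contradiction. ∎

Suppose that $S$ is not a polytope. After a translation, $0\in S$ and some vector $\xi$ lies in the closure of $\mathbb R_{\ge0}S$ but not in that cone. Use the model with $d=0$, and put $O=\operatorname{int}S$.

Choose $\zeta\in O$ so that $\xi/j+\zeta/l$ is regular for all positive integers $j,l$. Almost every $\zeta$ will do. Define
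$$A=\lim_j\lim_l\,(O-\xi/j-\zeta/l),\qquad B=\liminf_l\,\liminf_j\,\big(O-(\xi+\zeta/l)/j\big).$$
The limits defining $A$ exist pointwise, because a line meets a convex set in an interval and limits of convex sets are convex. So $A$ is good.

The property $\|(1-Q)E(\cdot)\|\le c_0$ holds for good sets. It passes to subsets and increasing unions, hence to lower limits. Approximating any $t$ by regular points shows that $O-t$ has this property. So $B$ has it, and $Q$ is injective on $E(B)\mathcal H$.

We claim that $A\cup\{0\}\subset B$ and $0\notin A$.

- Let $\theta\in A$. Then $\theta\in S$, and for some $j_0$ we have $\theta+\xi/j_0+s\zeta\in O$ for all small $s>0$. By convexity, $\theta+(\xi+\zeta/l)/j\in O$ for all large $l$ and all $j\ge j_0$. So $\theta\in B$.
- Each $\xi+\zeta/l$ is interior to $\mathbb R_{\ge0}S$, so $0\in B$.
- No $\xi/j$ lies in $S$, so $0\notin A$.

The constant function $\mathbf 1$ lies in $E(\{0\})\mathcal H$. Thus $\mathbf 1-R_A\mathbf 1$ is a nonzero element of $E(B)\mathcal H\cap\ker Q$. This contradiction shows that $S$ is a polytope.

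### 2.3. A trace, and central symmetry

Now let $d\ge1$. Then $E$ is the tensor product of the spectral measure of $(V_{(x',0)})$ and a spectral measure of Lebesgue type in the last $d$ variables.

Call a face of $S$ **vertical** if its direction space contains $\{0\}\times\mathbb R^d$. Every translate of a nonvertical face is $E$-null. Regularity of $t$ therefore depends only on its first $m$ coordinates, and almost every $t\in\mathbb R^m\times\{0\}$ is regular.

Let $\mathbb P=\int\mathbb P_z\,dz$ be the ergodic decomposition for $\mathbb Z^m\times\{0\}$. The algebra $\mathcal B$ of decomposable operators on $L^2(X)=\int^\oplus L^2(\mathbb P_z)\,dz$ has the trace $\operatorname{Tr}D=\int\operatorname{tr}D_z\,dz$. The shifts $V_{(0,v)}$ permute the components and preserve $dz$. So conjugation by them preserves $\mathcal B$ and $\operatorname{Tr}$.

Let $\mathcal N$ be the von Neumann algebra of operators on $\mathcal H=\ell^2(\mathbb Z^d;L^2(X))$ whose matrix entries satisfy
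$$D_{v,v'}\in\mathcal B,\qquad D_{v+u,v'+u}=V_{(0,u)}D_{v,v'}V_{(0,u)}^* .$$
It contains $Q$ and all $U_x$, hence all $E(A)$. For positive $D\in\mathcal N$ put $\tau(D)=\operatorname{Tr}D_{0,0}$. This is a normal trace, because for every $D\in\mathcal N$,
$$\tau(D^*D)=\sum_v\operatorname{Tr}(D_{v,0}^*D_{v,0})=\sum_v\operatorname{Tr}(D_{0,-v}D_{0,-v}^*)=\tau(DD^*).$$
Let $\mathcal L=\{D:\tau(|D|)<\infty\}$ be its trace ideal and $\overline{\mathcal L}$ the norm closure of $\mathcal L$.

The eigenvalues of an ergodic action are simple and form a group. Let $\chi(p)$ be the measure of the set of $z$ for which $x'\mapsto e^{ip\cdot x'}$ is an eigenvalue on $L^2(\mathbb P_z)$. Then
$$\tau\big(E(\{p\}\times G)\big)=\frac{\chi(p)\,|G|}{(2\pi)^d},\qquad\chi(0)=1,\qquad \chi(q)+\chi(p-q)\le1+\chi(p),\tag{5}$$
where $|G|$ is $d$-dimensional volume.

Let $F$ be a facet of $S$ and $F'$ the opposite face. Choose coordinates with $0\in F\subset\{\theta_1=0\}$ and $S\subset\{\theta_1\ge0\}$, and take $m=1$. Let $s\downarrow0$ through values for which $\pm se_1$ are regular. Up to null sets, the limits of $S\mp se_1$ are $F\cup\operatorname{int}S$ and $F'\cup\operatorname{int}S$. So these two sets are good.

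By (4) and polar decomposition, $\tau(E(F))=\tau(E(F'))$. Now (5) gives $|F|\le|F'|$. Thus $F'$ is a facet, and exchanging roles gives $|F|=|F'|$. By Minkowski's uniqueness theorem, a polytope is determined up to translation by its facet normals and facet volumes. Hence $S$ is centrally symmetric.

### 2.4. A compactness lemma

**Lemma 2.** *Let $m=2$ and $d\ge1$. Let $A$ be a pointwise limit of a sequence of regular translates of the polytope $S$. Put $H_0=\{\theta_1=0\}$ and $H=\{\theta_2=\psi(\theta_1)\}$, with $\psi$ affine. Then*
$$E(H_0)\,T\,E(H)\in\overline{\mathcal L}$$
*for every $T$ in the unital $C^*$-algebra generated by $Q$ and $E(A)$.*

*Proof.* We may assume that $T$ is a finite product of factors $Q$ and $E(A)$. All the operators decompose over $z$. Work first in $\mathcal H_z=\ell^2(\mathbb Z^d;L^2(\mathbb P_z))$. For almost every $z$, the countably many translates defining $A$ are regular there.

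Let $\mathbb E_1$ be conditional expectation onto the $\sigma_{e_1}$-invariant sets. Then $E(H_0)$ acts as $\mathbb E_1$ at each site $v\in\mathbb Z^d$.

*Step 1: an auxiliary norm.* For a column vector $\mathbf f=(f_1,\dots,f_r)\in\mathcal H_z^r$, define
$$G_{\mathbf f}=\sum_{v\in\mathbb Z^d}\mathbb E_1\big[\mathbf f(\cdot,v)\,\mathbf f(\cdot,v)^*\big],\qquad [\mathbf f]^2=\int\|G_{\mathbf f}\|_{HS}\,d\mathbb P_z .$$
Here $G_{\mathbf f}$ is a random positive semidefinite $r\times r$ matrix.

Disintegrate $\mathbb P_z=\int\mathbb P_y\,dy$ over the $\sigma_{e_1}$-invariant sets. Then $G_{\mathbf f}(y)=J_yJ_y^*$, where
$$J_y:\ell^2(\mathbb Z^d;L^2(\mathbb P_y))\to\mathbb C^r,\qquad J_yg=\sum_v\int\mathbf f(\cdot,v)\,g(\cdot,v)\,d\mathbb P_y .$$
The operator $J_y$ is linear in $\mathbf f$, and
$$[\mathbf f]^2=\int\|J_y\|_{\mathcal S_4}^2\,dy,\tag{6}$$
where $\mathcal S_4$ is the Schatten class. Thus $[\cdot]$ is a norm, equivalent for fixed $r$ to the Hilbert norm. Each $U_x$ is an isometry for it, because $\mathbb E_1$ commutes with the shifts. Also $Q$ is a contraction, because $0\le G_{Q\mathbf f}\le G_{\mathbf f}$.

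*Step 2: $T$ is bounded in this norm.* The space $\mathcal S_4$ is UMD, so the Hilbert transform is bounded on $L^2(\mathbb R;\mathcal S_4)$ [HNVW, Ch. 5]. The function $1_S$ is a finite product of indicators of half-spaces. It is therefore a Fourier multiplier on $L^2(\mathbb R^n;\mathcal S_4)$.

It is also a multiplier on $\ell^2(\mathbb Z^n;\mathcal S_4)$. To see this, take a Schwartz function $\phi$ with $\hat\phi=1$ on $S$, and compose with the bounded maps $(a_x)\mapsto\sum a_x\phi(\cdot-x)$ and $f\mapsto(\phi*f)|_{\mathbb Z^n}$.

Fejér means $b$ of translates of $1_S$ obey the same multiplier bound $M_0$. By (6), this bound also holds for sequences with values in $(\mathcal H_z^r,[\cdot])$. Transference to the isometries $U_x$ gives $[\sum b_xU_x\mathbf f]\le M_0[\mathbf f]$. Taking strong limits gives $[E(A)\mathbf f]\le M_0[\mathbf f]$. Consequently
$$[T\mathbf f]\le M[\mathbf f],\tag{7}$$
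with $M$ independent of $r$ and $z$.

*Step 3: the two hyperplanes.* Let $\Delta\subset\mathbb Z^d$ be finite. The matrix $\sum_{v\in\Delta}(\mathbb E_1\mathbf f(\cdot,v))(\mathbb E_1\mathbf f(\cdot,v))^*$ is at most $G_{\mathbf f}$ and has rank at most $|\Delta|$. Its trace is therefore at most $|\Delta|^{1/2}\|G_{\mathbf f}\|_{HS}$. Hence
$$\sum_i\|1_\Delta E(H_0)f_i\|^2\le|\Delta|^{1/2}[\mathbf f]^2.\tag{8}$$

Next let $f,g\in L^2(\mathbb P_z)$ have spectrum in $\{\theta_2=\psi(\theta_1)\}$. On such functions $V_{e_2}$ agrees with a unitary Borel function of $V_{e_1}$. Multiplication by a bounded $\sigma_{e_1}$-invariant function $h$ commutes with that unitary. Therefore
$$\langle hV_{e_2}f,V_{e_2}g\rangle=\langle hf,g\rangle .$$
So $\mathbb E_1[f\bar g]$ is invariant under both $\sigma_{e_1}$ and $\sigma_{e_2}$, and is constant by ergodicity. It follows that, if all $f_i\in E(H)\mathcal H_z$, then $G_{\mathbf f}$ is their Gram matrix:
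$$[\mathbf f]^2=\big\|(\langle f_i,f_j\rangle)_{i,j}\big\|_{HS}.\tag{9}$$

*Step 4: the trace estimate.* Put $Z=1_\Delta E(H_0)TE(H)$. Compress $Z^*Z$ to a finite-dimensional subspace of $E(H)\mathcal H_z$. Let $g_i$ be an orthonormal eigenbasis of the compression, with eigenvalues $\lambda_i$. Applying (7)–(9) with $f_i=\lambda_i^{1/2}g_i$ gives
$$\sum\lambda_i^2=\sum\|Zf_i\|^2\le M^2|\Delta|^{1/2}\Big(\sum\lambda_i^2\Big)^{1/2}.$$
Thus $\|ZZ^*\|_{HS}^2=\|Z^*Z\|_{HS}^2\le M^4|\Delta|$.

Let $D=E(H_0)TE(H)T^*E(H_0)\in\mathcal N$, so that $ZZ^*=1_\Delta D1_\Delta$. Integrating in $z$ gives
$$\sum_{v,v'\in\Delta}\operatorname{Tr}(D_{v,v'}^*D_{v,v'})\le M^4|\Delta| .$$
The summand depends only on $v-v'$. Letting $\Delta$ run through large cubes, we obtain $\tau(D^2)\le M^4$. So $1_{(\epsilon,\infty)}(D)\in\mathcal L$ for every $\epsilon>0$. Multiplying $E(H_0)TE(H)$ on the left by this projection changes it by at most $\sqrt\epsilon$ in norm. ∎

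### 2.5. The facets are centrally symmetric

For $n=2$ there is nothing to prove, so let $n\ge3$. Let $F$ be a facet of $S$, let $G_0$ be a facet of $F$, and let $G_1$ be the opposite face of $F$. We prove that the $(n-2)$-dimensional volumes satisfy $|G_0|\le|G_1|$. Exchanging roles and applying Minkowski's theorem to $F$ then finishes the proof.

Choose coordinates such that
$$S\subset\{\theta_1\ge0\},\qquad F\subset\{\theta_1=0,\ \theta_2\ge0\},\qquad 0\in G_0\subset\{\theta_1=\theta_2=0\},$$
and take $m=2$. A prime denotes reflection in the centre of $S$. The faces $G_0,G_1,G_0',G_1'$ project to points $0,q,p,p-q$ of $\mathbb R^2$, respectively.

Choose positive $r_j,s_j$ with $r_j\to0$ and $s_j/r_j\to0$, such that all $\pm s_je_1\pm r_je_2$ are regular. For signs $\alpha,\beta$ define the good sets
$$S_{\alpha\beta}=\lim_j\,(S-\alpha s_je_1-\beta r_je_2).$$
Explicitly, a point of $S$ belongs to $S_{\alpha\beta}$ exactly when $(\beta\nu_2,\alpha\nu_1)$ is lexicographically nonnegative for the inner normal $\nu$ of every facet containing it.

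The only vertical facets with $\nu_2=0$ are $F$ and $F'$. The other facet through $G_0$ has $\nu_2>0$. The face $G_1$ is either null, or lies in one other facet, which has $\nu_2<0$. Write $F_\circ$ for the relative interior of $F$. Up to null sets, we get
$$\begin{aligned}S_{++}\setminus S_{-+}&=F_\circ\cup G_0,&\quad S_{-+}\setminus S_{++}&=F_\circ'\cup G_1',\\ S_{+-}\setminus S_{--}&=F_\circ\cup G_1,&\quad S_{--}\setminus S_{+-}&=F_\circ'\cup G_0'.\end{aligned}$$

Put $\mathsf e=E(F_\circ)$, $\mathsf f=E(F_\circ')$ and
$$\mathsf a_+=E(G_0),\quad \mathsf a_-=E(G_1),\quad \mathsf b_+=E(G_1'),\quad \mathsf b_-=E(G_0').$$
The last four projections belong to $\mathcal L$ by (5). Let $R_+$ and $R_-$ be the idempotents of $S_{-+}$ and $S_{--}$. By (4),
$$W_\pm=(\mathsf f+\mathsf b_\pm)R_\pm(\mathsf e+\mathsf a_\pm)$$
is invertible from $(\mathsf e+\mathsf a_\pm)\mathcal H$ onto $(\mathsf f+\mathsf b_\pm)\mathcal H$.

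The idempotents $R_\pm$ have the same kernel, so $R_-R_+=R_-$. Therefore
$$(R_+-R_-)\mathsf e=(1-R_-)\,E(S_{-+}\setminus S_{--})\,R_+\mathsf e .$$
Up to a null set, $S_{-+}\setminus S_{--}$ lies in the vertical facets with $\nu_2\ne0$. These lie in finitely many hyperplanes $H$ as in Lemma 2. Also $\mathsf e\le E(H_0)$. Lemma 2 with $T=R_+^*$ shows, after taking adjoints, that $(R_+-R_-)\mathsf e\in\overline{\mathcal L}$.

What remains is the invariance of Breuer's Fredholm index, which we verify directly. By adding to $W_-$ an element of $\mathsf f\mathcal N\mathsf e$ of small norm, we can arrange that
$$D:=W_+-W_-\in\mathcal L$$
while keeping $W_-$ invertible between the same spaces. Let $Y_\pm\in\mathcal N$ be the inverses, so that $Y_\pm W_\pm=\mathsf e+\mathsf a_\pm$ and $W_\pm Y_\pm=\mathsf f+\mathsf b_\pm$. Modulo $\mathcal L$,
$$Y_+\equiv Y_+W_-Y_-\equiv Y_+W_+Y_-\equiv Y_- .$$
So $D_1:=Y_+-Y_-\in\mathcal L$. Now
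$$\mathsf a_+-\mathsf a_-=Y_+D+D_1W_-,\qquad \mathsf b_+-\mathsf b_-=DY_++W_-D_1 .$$
The right sides have equal traces. By (5), this says
$$(1+\chi(p))\,|G_0|=(\chi(q)+\chi(p-q))\,|G_1|\le(1+\chi(p))\,|G_1| .$$
Hence $|G_0|\le|G_1|$, and Theorem B is proved. ∎

## 3. Geometry of the local spectra

Fix $x\in\Omega$, and let $h$ be the support function of $K-x$. The ellipse (2) lies in $K$ exactly when
$$(\ell\cdot y)^2\le1+2\,\ell\cdot a\qquad\text{for all }\ell\in(K-x)^\circ .\tag{10}$$
Equality for $\ell$ means that the ellipse touches the hyperplane $\{z:\ell\cdot(z-x)=1\}$, which then supports $K$. Such $\ell$ form the compact **contact set**.

Applying (10) to $\ell=\pm u/h(\pm u)$ and eliminating $a$ gives
$$(u\cdot y)^2\le h(u)h(-u).\tag{11}$$
Equality holds exactly when the ellipse touches both supporting hyperplanes orthogonal to $u$.

Suppose that $0=\sum t_i\ell_i$ is a convex combination of contact vectors, with all $t_i>0$. Then (10) gives
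$$\sum t_i(\ell_i\cdot y')^2\le1\quad(y'\in B_x),\qquad\text{with equality at }y'=y.\tag{12}$$
In particular $y\in\partial B_x$.

If instead $0$ is outside the convex hull of the contact set, some vector $b$ has $\ell\cdot b>0$ on that set. For small $\epsilon>0$, replacing $a$ by $a+\epsilon b$ makes (10) strict, so $y\in\operatorname{int}B_x$. Likewise, translating the ellipse by $-\epsilon b$ moves it into $\Omega$.

Put $K^s=(K-K)/2$. Let $\mathcal U$ be the countable set of unit normals to the $(n-1)$-dimensional faces of $K^s$.

**Lemma 3.** *If $S_x$ is a polytope, each vertex $v$ satisfies $h(v)h(-v)=1$ and $v/|v|\in\mathcal U$.*

*Proof.* Let $y$ be relatively interior to the facet $\Sigma=\{y\in B_x:v\cdot y=1\}$, and choose an ellipse (2) in $K$. Since $y\in\partial B_x$, we have (12).

The convex quadratic form in (12) attains its maximum over $\Sigma$ at a relatively interior point. So it equals $1$ on $\Sigma$, and therefore equals $(v\cdot y')^2$ identically. Thus all $\ell_i$ are nonzero multiples of $v$, and both signs occur. The equality case of (11) gives $h(v)h(-v)=1$.

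Equality in (10) determines $v\cdot a$ independently of $y$. The ellipse therefore touches the two supporting hyperplanes at parameters $s_0$ and $s_0+\pi$ that do not depend on $y$, with $\sin s_0>0$. The contact points $x+p$ and $x+q$ satisfy
$$(1+\cos s_0)\,p-(1-\cos s_0)\,q=2y\sin s_0 .$$
As $y$ varies in an $(n-1)$-dimensional set, the direction spaces of the two faces of $K$ with normals $\pm v$ must together span $v^\perp$. So the face of $K^s$ with normal $v$ has dimension $n-1$. ∎

**Proposition 4.**

(a) *If $K$ is strictly convex, no $S_x$ is a polytope.*

(b) *If $n\ge3$, then for almost every $x\in\Omega$ the body $S_x$ is not a polytope with centrally symmetric facets.*

(c) *If $n=2$ and every $S_x$ is a polygon, then $K$ is a centrally symmetric polygon.*

*Proof.* (a) Here $\mathcal U$ is empty.

(b) By Lemma 3, the vertices of a polytope $S_x$ have the form
$$v_u(x)=\frac{u}{\sqrt{(h_K(u)-u\cdot x)(h_K(-u)+u\cdot x)}},\qquad u\in\mathcal U .$$
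A centrally symmetric facet has dimension at least two. So it has four distinct vertices satisfying
$$v_{u_1}(x)+v_{u_2}(x)-v_{u_3}(x)-v_{u_4}(x)=0 .$$
The $u_i$ are pairwise nonparallel, because the hyperplane of the facet misses $0$.

Fix such a quadruple. The left side is real analytic on the intersection of four open slabs, which is a convex set containing $\Omega$. It is unbounded near a boundary point lying on just one of the eight bounding hyperplanes. So its zero set is null. There are only countably many quadruples.

(c) *Step 1: $K^s$ has countably many extreme points.* Write an extreme point as $y=(p-q)/2$, with $p,q$ extreme in $K$, and put $x=(p+q)/2$. If $x\in\partial K$, then $[p,q]$ is one of the countably many edges of $K$.

If $x\in\Omega$, the segment $[p,q]$ is a degenerate ellipse (2), so $y\in B_x\subset K^s$. Let $v$ be a vertex of $S_x$ with $v\cdot y=1$. Lemma 3 and the equality case of (11) give $h_{K^s}(v)=1$. Thus the inequalities defining the polygon $B_x$ near $y$ hold on $K^s$. The two sets therefore coincide near $y$, and $y$ is isolated among the extreme points.

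*Step 2: every nondegenerate filled ellipse $\mathcal E\subset K^s$ centred at $0$ has a translate in $K$.* Take $c+t\mathcal E\subset K$ with $t$ maximal. By (a), $K$ is not an ellipse. So the boundary of $c+t\mathcal E$ passes through some $x\in\Omega$. Write this curve in the form (2).

By maximality it cannot be translated into $\Omega$. Hence (12) holds and $y\in\partial B_x$. Choose a vertex $v$ of $S_x$ with $v\cdot y=1$. By Lemma 3 and (11), the ellipse touches both supporting lines orthogonal to $v$. So $t\,h_{\mathcal E}(v)=h_{K^s}(v)\ge h_{\mathcal E}(v)$, and $t\ge1$.

*Step 3: opposite edges of $K$ have equal lengths.* Choose linear coordinates in which a given edge of $K^s$ is $[s_0,s_1]\times\{1\}$. For $s_0<s<s_1$, consider the ellipses with support functions
$$\big((su_1+u_2)^2+r^2u_1^2\big)^{1/2}.$$
They lie in $K^s$ for small $r>0$. Let $\mathcal E_s$ be the largest one in $K^s$, with parameter $r(s)$. The function $r(s)^2+s^2$ is an infimum of affine functions of $s$. It is thus concave, and $r$ is continuous on $(s_0,s_1)$.

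By maximality, $\mathcal E_s$ touches $\partial K^s$ at a point other than $\pm(s,1)$. At that point $K^s$ has a unique unit normal $u'$, which is not parallel to $e_2$. By Step 1, $u'$ belongs to a fixed countable set.

A translate $c(s)+\mathcal E_s\subset K$ exists by Step 2. It must satisfy
$$c(s)\cdot u=\tfrac12\big(h_K(u)-h_K(-u)\big)\qquad\text{for }u=e_2\text{ and }u=u'.$$
So $c(s)$ is unique, hence continuous in $s$, and it takes only countably many values. It is therefore a constant $c$.

Thus $c\pm(s,1)\in K$ for all $s\in(s_0,s_1)$. The two faces of $K$ with normals $\pm e_2$ each have length at least $s_1-s_0$. Their average length is $s_1-s_0$, so their lengths are equal.

By Step 1, the surface area measure of $K^s$ is purely atomic. It is the average of the surface area measures of $K$ and $-K$, so these are purely atomic too. By Step 3 they coincide, and $K$ is centrally symmetric. At its centre $x$ we have $K-x=B_x$, which is a polygon. ∎

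## 4. The gap function

For a convex body $S$, let $PW_S\subset L^2(\mathbb R^n)$ be the space of functions with spectrum in $S$. Its reproducing kernel is $\Phi_S(u-v)$, where
$$\Phi_S(u)=(2\pi)^{-n}\int_Se^{iu\cdot\theta}\,d\theta,\qquad\rho(S):=\Phi_S(0)=\frac{|S|}{(2\pi)^n}.$$
Fix $C\ge1$ and define two sets of measures on $\mathbb R^n$, with the vague topology.

- $\mathcal I(S)$ consists of the counting measures of sets $\Gamma$, possibly empty, whose Gram matrix $\big(\Phi_S(\gamma-\gamma')/\rho(S)\big)$ lies between $C^{-1}$ and $C$.
- $\mathcal F(S)$ consists of the positive measures $\eta$ with
$$C^{-1}\|f\|_2^2\le\rho(S)^{-1}\int|f|^2d\eta\le C\|f\|_2^2\qquad(f\in PW_S).$$

Locally uniformly in $S$, the sets in $\mathcal I(S)$ are uniformly separated, and the measures in $\mathcal F(S)$ have uniformly bounded mass on unit balls. Both conditions are closed under joint limits $S_j\to S$, $\eta_j\to\eta$. For $\mathcal I$, use finite Gram matrices. For $\mathcal F$, test on the dense set of $f$ with $\hat f\in C_c^\infty(\operatorname{int}S)$.

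Fix $\varphi\in C_c(\mathbb R^n)$, supported in the unit ball, with $\varphi\ge0$ and $\int\varphi=1$. The **intensity** of a translation-invariant random measure $\eta$ is
$$\iota=\mathbb E\sum_{\gamma\in\operatorname{supp}\eta}\varphi(\gamma)\in[0,\infty].$$
This is the expected number of support points per unit volume. The sum is lower semicontinuous in $\eta$. On counting measures it equals the continuous functional $\int\varphi\,d\eta$.

Define $\delta_C(S)$ as the infimum of all the numbers
$$1-\iota/\rho(S)\quad(\text{invariant laws on }\mathcal I(S)),\qquad \iota/\rho(S)-1\quad(\text{invariant laws on }\mathcal F(S)).$$
By the compactness just noted, the infimum is attained and $\delta_C$ is lower semicontinuous. The empty set gives $\delta_C\le1$.

**Lemma 5.** *We have $\delta_C(S)\ge0$. If $\delta_C(S)=0$, then $L^2(S)$ has a Riesz basis of exponentials.*

*Proof.* This is the trace proof of Landau's density theorem, together with its equality case. Take an invariant law of finite intensity on $\mathcal I(S)$ or $\mathcal F(S)$. Almost surely $\Gamma=\operatorname{supp}\eta$ is locally finite. The bounded operator
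$$J:PW_S\to\ell^2(\Gamma),\qquad Jf=\big(\eta(\{\gamma\})^{1/2}f(\gamma)\big)_\gamma,$$
is surjective in the first case and bounded below in the second.

Write $J=W|J|$ and $g_\gamma=W^*1_{\{\gamma\}}$. These functions depend measurably and equivariantly on $\eta$. With $I=[0,1)^n$, invariance gives
$$\mathbb E\sum_{\gamma\in\Gamma\cap I}\int_{\mathbb R^n}|g_\gamma|^2=\mathbb E\sum_{\gamma\in\Gamma}\int_I|g_\gamma|^2 .$$
Therefore
$$\iota-\rho(S)=\mathbb E\sum_{\gamma\in\Gamma\cap I}\big(1-\|g_\gamma\|_2^2\big)-\mathbb E\int_I\Big(\rho(S)-\sum_\gamma|g_\gamma(u)|^2\Big)du .$$
The summand in the first term is the diagonal of the projection onto $(\operatorname{ran}J)^\perp$. The integrand in the second is the diagonal of the reproducing kernel of $\ker J$.

Hence $\iota\le\rho(S)$ on $\mathcal I(S)$ and $\iota\ge\rho(S)$ on $\mathcal F(S)$. In either case, equality and invariance force $J$ to be invertible almost surely. Then the masses $\eta(\{\gamma\})$ are bounded above and below, and $\{e^{i\gamma\cdot\theta}\}_{\gamma\in\Gamma}$ is a Riesz basis of $L^2(S)$. ∎

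Lemma 5, Theorem B and Proposition 4 prove part 3 of Theorem A.

## 5. From local spectra to polynomials

We use two published results. Berman, Boucksom and Witt Nyström [BBW] proved that, for a Bernstein–Markov measure,
$$N_k^{-1}\beta_k\,d\mu\to\mu_K\quad\text{weakly}.\tag{13}$$
Burns, Levenberg, Ma'u and Révész [BLMR] proved that, for every convex body, the inscribed-ellipse body $B_x$ is the unit ball of the Baran metric, and that
$$d\mu_K=n!\,\rho(S_x)\,dx\quad\text{on }\Omega.\tag{14}$$

Comparison with tensor Legendre polynomials at the centres of small cubes gives, for compact $L\subset\Omega_0$,
$$\sup_L|p|^2\le C_L\,k^n\|p\|^2\qquad(p\in\mathcal P_k).\tag{15}$$
When $\Omega_0=\Omega$, this implies the Bernstein–Markov property. Indeed, take $L=x+(1-\epsilon)(K-x)$ with $x\in\Omega$, and apply Chebyshev's growth inequality on chords through $x$.

The next proposition is due to Huang [H] for centrally symmetric bodies; see [KL] for the ball and the simplex. We need it for all convex bodies. The passage from the diagonal to the full kernel is in the spirit of Lubinsky's method, used in [KL].

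**Proposition 6.** *If $x_k\to x\in\Omega_0$, then locally uniformly in $u,v\in\mathbb R^n$,*
$$w(x)\,k^{-n}\,\mathcal K_k(x_k+u/k,\ x_k+v/k)\to\Phi_{S_x}(u-v).$$

*Proof.* Write $\tilde p(u)=(w(x)k^{-n})^{1/2}p(x_k+u/k)$. For $D>\operatorname{diam}K$ and small $\epsilon>0$, put
$$h_k(z)=(1-|z-x_k|^2/D^2)^{\lfloor\epsilon k\rfloor}.$$
On $K$ this is at most $1$, and it is exponentially small outside any fixed neighbourhood of $x$. Moreover $h_k(x_k+u/k)\to1$ locally uniformly.

*Local limits.* Let $p_k\in\mathcal P_k$ with $\|p_k\|\le1$. By (15) and Bernstein's inequality on segments, the functions $\tilde p_k$ are locally bounded and equicontinuous. Any subsequential limit $f$ has $\|f\|_2\le1$ by Fatou's lemma. We claim that $f\in PW_{S_x}$.

By (15) and the Bernstein–Markov property, $p_kh_k=O(k^{n/2})$ on $K$. Take an ellipse (2) in $K$, a number $0<r<1$, and $u\in\mathbb R^n$. The functions
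$$s\mapsto (w(x)k^{-n})^{1/2}\,(p_kh_k)\Big(x_k+\frac uk+ry\sin\frac sk+ra\Big(\cos\frac sk-1\Big)\Big)$$
are uniformly bounded for large $k$ and have frequencies in $[-1-2\epsilon,1+2\epsilon]$. They converge to $f(u+sry)$. Since $u$ is arbitrary, $\hat f$ is supported in $\{\theta:r|\theta\cdot y|\le1+2\epsilon\}$. Letting $r\to1$ and $\epsilon\to0$, for each $y\in B_x$, proves the claim.

*The diagonal.* We show that
$$\liminf_k w(x)k^{-n}\beta_k(x_k)\ge\rho(S_x).\tag{16}$$
First let $\mu$ be Lebesgue measure on $K$, and fix $0<r<1$. For $x'$ near $x$ and $k$ large, the map $z\mapsto x'+r(z-x_k)$ sends $K$ into $K$. The extremal property of $\beta_k$ gives $\beta_k(x')\le r^{-n}\beta_k(x_k)$. Average over $x'$ near $x$, and use (13), (14) and $N_k\sim k^n/n!$. Shrinking the neighbourhood and letting $r\to1$ gives (16).

For general $\mu$, let $K'=x+(1+\epsilon)(K-x)$. Its local spectrum at $x$ is $S_x/(1+\epsilon)$. Let $p_k$ be the normalized kernel at $x_k$, of degree $\lfloor(1-2\epsilon)k\rfloor$, for Lebesgue measure on $K'$. By (15) for $K'$, we have $p_k=O(k^{n/2})$ on $K$. Hence $p_kh_k\in\mathcal P_k$ satisfies
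$$\|p_kh_k\|^2\le w(x)+o(1),\qquad \liminf_k k^{-n}|(p_kh_k)(x_k)|^2\ge\Big(\frac{1-2\epsilon}{1+\epsilon}\Big)^n\rho(S_x).$$
Letting $\epsilon\to0$ proves (16).

*Conclusion.* Every subsequential limit $f$ of $\tilde\kappa_{k,x_k}$ lies in the unit ball of $PW_{S_x}$, and $f(0)\ge\rho(S_x)^{1/2}$ by (16). The equality case of Cauchy–Schwarz gives $f=\rho(S_x)^{-1/2}\Phi_{S_x}$. This proves the case $v=0$. For the general case, replace $x_k$ by $x_k+v_k/k$ with $(v_k)$ bounded. ∎

For $y\in K$ put
$$\eta_{k,y}=\sum_{\lambda\in\Lambda_k}a_{k,\lambda}\,\beta_k(\lambda)\,\delta_{k(\lambda-y)},$$
where $\delta_u$ is the unit mass at $u$.

**Lemma 7.** *If $x_k\to x\in\Omega_0$, then $(\eta_{k,x_k})$ is vaguely precompact. Its limits lie in $\mathcal I(S_x)$ for a $C$-interpolating family, and in $\mathcal F(S_x)$ for a $C$-sampling family.*

*Proof.* Test the upper bound in (1) on normalized kernels and use Proposition 6. This bounds the masses of $\eta_{k,y}$ on compact sets, uniformly for $y$ near $x$. For interpolation, the assertion then follows from convergence of finite Gram matrices.

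For sampling, let $\eta$ be a limit, and put $S=S_x$ and $\rho=\rho(S)$. Let $f$ be a finite combination of translates of $\Phi_{(1-\epsilon)S}$. By Proposition 6, the corresponding combinations $p_k$ of kernels of degree $\lfloor(1-\epsilon)k\rfloor$ satisfy $\tilde p_k\to f$ locally uniformly and $\|p_k\|\to\|f\|_2$. Also, for fixed $R$,
$$\sum_{k|\lambda-x_k|\le R}a_{k,\lambda}|p_k(\lambda)|^2=(1+o(1))\,\rho^{-1}\int_{|u|\le R}|\tilde p_k|^2\,d\eta_{k,x_k}.$$
This gives the upper bound for $\eta$, first for these $f$ and then, by density, on $PW_S$.

For the lower bound, let $j$ be the largest odd integer at most $\epsilon k$, and put
$$g_k(z)=\frac{\sin(j\arcsin s)}{js},\qquad s=\frac{|z-x_k|}{D}.$$
This is a polynomial in $z$ of degree $j-1$, and $|g_k|\le\min(1,1/(js))$ on $K$. Moreover
$$g_k(x_k+u/k)\to g^\epsilon(u):=\frac{\sin(\epsilon|u|/D)}{\epsilon|u|/D}.$$

Apply the lower bound in (1) to $p_kg_k$. By the upper bound for $p_k$, the nodes with $k|\lambda-x_k|>R$ contribute $O((\epsilon R)^{-2})$. Letting $k\to\infty$ and then $R\to\infty$ gives
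$$C^{-1}\|fg^\epsilon\|_2^2\le\rho^{-1}\int|f|^2d\eta .$$
By the upper bound for $\eta$, this extends to all $f\in PW_{(1-\epsilon)S}$. Let $\epsilon\to0$ with $f$ fixed, and use density once more. ∎

To control the nodes outside $\Omega_0$, we need the non-strict bounds of [AMO, BO] in the present generality.

**Lemma 8.** *Parts 1 and 2 of Theorem A hold with $\delta$ replaced by $0$.*

*Proof.* Let $L\subset K$ be closed. Suppose that $M_k\subset\mathcal P_k$ are subspaces on which
$$\|p\|^2\le C\sum_{\lambda\in\Lambda_k\cap L}a_{k,\lambda}|p(\lambda)|^2 .$$
We claim that $\limsup\dim M_k/N_k\le\mu_K(L)$.

Take a real polynomial $q$, of degree $l$, with $|q|\ge1$ on $L$ and $|q|<1/C$ on $K$ outside a given neighbourhood of $L$. The upper bound in (1) gives $\|p\|\le C\|qp\|$ on $M_k\cap\mathcal P_{k-l}$. This subspace has codimension $o(N_k)$ in $M_k$.

Let $T_k(\phi)$ be the compression to $\mathcal P_k$ of multiplication by $\phi$. For fixed $j$, the operators $T_k(q^2)^j-T_k(q^{2j})$ are uniformly bounded and vanish on $\mathcal P_{k-2jl}$. Their traces are thus $o(N_k)$. By (13), the eigenvalue distribution of $T_k(q^2)$ converges to the distribution of $q^2$ under $\mu_K$. The min–max principle gives
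$$\limsup_k\dim M_k/N_k\le\mu_K\{|q|\ge1/C\}.$$
Shrinking the neighbourhood proves the claim.

For interpolation, take $L=A$ and let $M_k$ be the span of the kernels at $\Lambda_k\cap A$. For sampling, take $L=K\setminus A$ and let $M_k$ be the space of polynomials vanishing on $\Lambda_k\cap A$. ∎

**Proposition 9.** *Let $x_k\to x\in\Omega_0$, $r_k\to0$ and $kr_k\to\infty$. For the Euclidean balls $\mathbb B(x_k,r_k)$, put*
$$d_k=\frac{\#(\Lambda_k\cap\mathbb B(x_k,r_k))}{N_k\,\mu_K(\mathbb B(x_k,r_k))}.$$
*Then $\limsup d_k\le1-\delta_C(S_x)$ for a $C$-interpolating family, and $\liminf d_k\ge1+\delta_C(S_x)$ for a $C$-sampling family.*

*Proof.* Pass to a subsequence on which $d_k$ converges in $[0,\infty]$. By (14), the denominator is asymptotic to $\rho(S_x)k^n|\mathbb B(x_k,r_k)|$.

Choose $y_k$ uniformly at random in $\mathbb B(x_k,r_k\pm1/k)$, with the plus sign for interpolation and the minus sign for sampling. By Lemma 7, a subsequence of the laws of $\eta_{k,y_k}$ converges to a law on $\mathcal I(S_x)$ or on $\mathcal F(S_x)$, respectively. The limit is translation invariant, because $kr_k\to\infty$. Let $\iota$ be its intensity.

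For interpolation, continuity and the uniform local mass bound give
$$\iota=\lim_k\mathbb E\sum_\lambda\varphi(k(\lambda-y_k))\ge\rho(S_x)\lim_k d_k .$$
For sampling, lower semicontinuity gives
$$\iota\le\liminf_k\mathbb E\sum_\lambda\varphi(k(\lambda-y_k))\le\rho(S_x)\lim_k d_k .$$
The definition of $\delta_C$ finishes the proof. ∎

**Proof of Theorem A, parts 1 and 2.** Put $\nu_k=N_k^{-1}\sum_{\lambda\in\Lambda_k}\delta_\lambda$.

For interpolation, these measures have mass at most one. Let $\nu$ be a weak subsequential limit. Lemma 8 gives $\nu\le\mu_K$.

Let $x\in\Omega_0$ be a point at which the derivative $d\nu/d\mu_K$ along balls exists. Choose radii $r_j\to0$ with $\nu(\partial\mathbb B(x,r_j))=0$. Then choose degrees $k_j$ in the subsequence so large that $k_jr_j\to\infty$ and
$$|(\nu_{k_j}-\nu)(\mathbb B(x,r_j))|\le r_j^n/j .$$
Proposition 9 gives $(d\nu/d\mu_K)(x)\le1-\delta(x)$. Thus $\nu\le(1-\delta)\mu_K$, and part 1 follows from the portmanteau theorem.

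For sampling, pass to a subsequence realizing $\liminf\nu_k(A)$, which we may assume finite. Let $\nu$ be a weak subsequential limit of $\nu_k|_A$. Lemma 8, applied to neighbourhoods of compact subsets of $A$, gives $\nu\ge\mu_K$ on $A$. The same differentiation argument gives $\nu\ge(1+\delta)\mu_K$ on $A\cap\Omega_0$. Since $\nu(A)\le\liminf\nu_k(A)$, part 2 follows. ∎

**Proof of the Corollary.** Take $A=K$ in Theorem A and
$$c(K,C)=n!\int_\Omega\delta_C(S_x)\,\rho(S_x)\,dx>0 .$$
For $n\ge3$ this is positive for every $K$, and it is lower semicontinuous in $K$ by Fatou's lemma. Sampling and interpolation are invariant under affine changes of variable. By John's theorem we may therefore assume $\mathbb B(0,1)\subset K\subset\overline{\mathbb B}(0,n)$. These bodies form a compact family, on which $c(K,C)$ has a positive minimum. ∎
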